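\documentclass[reqno,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{\mathrm d}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{{\mathbf\Delta}}
\newcommand{\ppi}{{\boldsymbol\pi}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\wg}[1]{|D#1|_w}
\newcommand{\test}[1]{{\rm Test}(#1)}
\newcommand{\CD}{{\sf CD}}
\newcommand{\MCP}{{\sf MCP}}
\newcommand{\I}{\mathcal I}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On Laplacian comparison in branching metric measure spaces and applications}
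\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper has three aims. In none of them is infinitesimal strict convexity or any form of non-branching assumed.
\begin{itemize}
\item[i)] To prove the sharp Laplacian comparison, for distance functions and for $c$-concave functions, on every $\MCP(K,N)$ space, and to show that it characterizes these spaces. For distance functions we also obtain the lower bound off the cut locus.
\item[ii)] To prove, on every $\CD^*(K,N)$ space, the sharp comparison for the distance from a set with an upper bound on the mean curvature. In particular, $\CD^*(K,N)$ implies $\MCP(K,N)$.
\item[iii)] To deduce the L\'evy--Gromov inequality, and E.~Milman's extension of it, on every compact $\CD(K,N)$ space.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}
On a Riemannian manifold with Ricci curvature at least $K$ and dimension at most $N$, the distance $u$ from a point $x_0$ satisfies
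\begin{equation}\label{eq:base}
\Delta u\le (N-1)\ct(u)\qquad\text{away from }x_0
\end{equation}
in the sense of distributions. Here $\ct=\sn'/\sn$, and $\sn$ solves $\sn''+\frac K{N-1}\sn=0$ with $\sn(0)=0$, $\sn'(0)=1$. The question behind this paper is whether the synthetic curvature bounds of Lott--Villani \cite{LV} and Sturm \cite{St} suffice, by themselves, for \eqref{eq:base}.

Gigli \cite{G} defined the Laplacian $\bd g$ of a function on a metric measure space as a set of measures. His Theorem 5.14 and Corollary 5.15 give \eqref{eq:base}, and its analogue for $c$-concave functions, on $\CD(K,N)$ spaces which are \emph{infinitesimally strictly convex}. Cavalletti and Mondino \cite{CM20} treated distance functions on $\MCP(K,N)$ spaces which are \emph{essentially non-branching}, and also found a representation formula and a lower bound. Under the latter assumption the comparison has been refined by mean curvature bounds \cite{Ke,BKMW}, and the L\'evy--Gromov inequality is known \cite{CM17}.

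Neither additional assumption follows from the curvature bound, and neither passes to measured Gromov--Hausdorff limits. We show that all the inequalities just mentioned hold without them. We begin with an example, which dictates the form of the statements.

\subsection{The plane with the sup norm}\label{se:example}
The space $(\R^2,\|\cdot\|_\infty,\mathcal L^2)$ is $\CD(0,2)$ (see the last theorem in \cite{Vi}). It violates both assumptions, although it is a limit of normed planes satisfying both. Let $u(x)=\|x\|_\infty$, let $\phi\in C_c^\infty(\{|x_2|<x_1/2\})$ with $|\phi|\le\frac12$, and put
\[
V:=\frac xu+(0,\phi).
\]
Then $\|V\|_\infty=Du(V)=1$ a.e., so $V$ is one of the gradients of $u$. Hence
\[
({\rm div}\,V)\,\mathcal L^2=\Big(\frac1u+\partial_2\phi\Big)\mathcal L^2\ \in\ \bd u|_{\R^2\setminus\{0\}}.
\]
Since $\partial_2\phi$ can be arbitrarily large, \emph{no} upper bound holds for all the elements of $\bd u$. What one can hope for is that \emph{some} element satisfies \eqref{eq:base}, as happens here for $\phi=0$.

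In this example the geodesics issuing from the origin split and merge everywhere, so they do not partition the space. They still define a partial order: $x\preceq y$ if $x$ lies on a geodesic from the origin to $y$. We shall estimate the measure of sets which are closed downward for this order. Duality, in the form of the Hahn--Banach theorem and of Strassen's marriage theorem, then turns these estimates into measures on curves.

\subsection{The general case}
Let $(X,\sfd,\mm)$ be a proper geodesic metric measure space and $u=\sfd(\cdot,E)$ the distance from a closed set.

\medskip\noindent{\bf Section \ref{se:lap}.} No curvature bound is assumed here. We show that an upper bound for one element of $\bd u$ is equivalent to a Bishop--Gromov monotonicity for all downward closed compact sets. It is also equivalent to a formula of integration in polar coordinates along rays which may overlap.

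\medskip\noindent{\bf Section \ref{se:comp}.} On every $\MCP(K,N)$ space, each locally Lipschitz $c$-concave function $\varphi$ admits $\mu\in\bd\varphi$ with
\[
\mu\le\big(1+(N-1)\wg\varphi\ct(\wg\varphi)\big)\mm
\]
(Theorem \ref{thm:cc}). This is the bound of \cite[Theorem 5.14]{G}. Moreover, $\MCP(K,N)$ is \emph{equivalent} to the validity of \eqref{eq:base}, together with $\wg u=1$, for all base points (Theorem \ref{thm:main}). So the curvature assumption cannot be weakened. Finally, if $\varrho(x)$ is the greatest length by which a geodesic from $E$ to $x$ can be prolonged while remaining minimizing, a single $\mu\in\bd u$ satisfies
\[
\mu\le(N-1)\ct(u)\,\mm,\qquad\qquad\mu\ge-(N-1)\ct(\varrho)\,\mm\quad\text{on }\{\varrho>0\}
\]
(Theorem \ref{thm:two}). These are the two bounds of \cite{CM20}.

\medskip\noindent{\bf Section \ref{se:mean}.} On every $\CD^*(K,N)$ space, an upper bound for $\bd u$ near $E$ propagates according to the sharp Riccati equation (Theorem \ref{thm:mean}). The key step is an inequality relating the optimal constants in Hall's marriage condition between three level sets of $u$. As a special case, $\CD^*(K,N)$ implies $\MCP(K,N)$. Rajala \cite{Ra12} proved that $\CD(K,N)$ implies $\MCP(K,N)$. For $\CD^*(K,N)$ the implication is due to Cavalletti and Sturm \cite{CS} in the non-branching case, and Rajala \cite{Ra13} asked whether that assumption is needed.

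\medskip\noindent{\bf Section \ref{se:iso}.} On every $\CD(K,N)$ space with $\mm(X)=1$ and diameter at most $D<\infty$ we prove
\[
\mm^+(A)\ge\I_{K,N,D}(\mm(A))\qquad\text{for all Borel sets }A,
\]
where $\I_{K,N,D}$ is the model profile of \cite{Mi} (Theorem \ref{thm:iso}). The proof in \cite{CM17} rests on the localization technique of Klartag \cite{Kl}. We go back instead to the scheme of Gromov \cite{Gr} and Milman \cite{Mi}, applying a mean curvature comparison on both sides of an extremal configuration. We do not prove the localization theorem itself in branching spaces, and we do not know whether it holds there.

\section{Preliminaries}
\subsection{Metric measure spaces and Laplacian}
Throughout, $(X,\sfd)$ is proper, geodesic and not a point, and $\mm$ is a Radon measure with full support. Properness and the existence of geodesics are automatic under the curvature conditions below. Geodesics are minimizing and have constant speed, $\ell(\gamma)$ is the length of $\gamma$, and $\e_t(\gamma):=\gamma_t$. Signed Radon measures on an open set $\Omega$ are only required to be finite on compact subsets. $\test\Omega$ is the space of Lipschitz functions with compact support in $\Omega$.

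We recall what we need from \cite[Sections 2--4]{G}. For $g$ locally Lipschitz, $\wg g$ is the minimal $p$-weak upper gradient; the exponent $p\in(1,\infty)$ is fixed and arbitrary. It is bounded by the ascending slope of $g$. By a \emph{test plan} we mean a finite measure $\ppi$ on uniformly Lipschitz curves lying in a bounded set, with $(\e_t)_\sharp\ppi\le C\mm$ for all $t$. For a test plan and each $t$,
\begin{equation}\label{eq:ug}
|g(\gamma_t)-g(\gamma_0)|\le\int_0^t\wg g(\gamma_s)|\dot\gamma_s|\,\d s\qquad\ppi\text{-a.e.},
\end{equation}
and
\begin{equation}\label{eq:l1}
\frac1t\int_0^t\wg g(\gamma_s)\,\d s\to\wg g(\gamma_0)\qquad\text{in }L^1(\ppi)\text{ as }t\downarrow0.
\end{equation}
For locally Lipschitz $f,g$ put
\[
D^+f(\nabla g):=\wg g\,\inf_{\eps>0}\frac{\wg{(g+\eps f)}-\wg g}\eps,\qquad D^-f(\nabla g):=-D^+(-f)(\nabla g).
\]
The infimum is a monotone limit as $\eps\downarrow0$. The function $D^+f(\nabla g)$ is sublinear in $f$, and $D^+f(\nabla(-g))=D^+(-f)(\nabla g)$. It is local: it does not change a.e.\ on a Borel set if $f$ and $g$ are unchanged on that set. For $f\ge0$ and $0\le\psi\in C^1(\R)$, the Leibniz and chain rules give
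\begin{equation}\label{eq:leib}
D^+(f\psi(g))(\nabla g)\le\psi(g)D^+f(\nabla g)+f\psi'(g)\wg g^2 .
\end{equation}
Write $T_g(f):=\int D^+f(\nabla g)\,\d\mm$. A signed Radon measure $\mu$ on $\Omega$ belongs to $\bd g|_\Omega$ if
\begin{equation}\label{eq:deflap}
-T_g(f)\le\int f\,\d\mu\le T_g(-f)\qquad\forall f\in\test\Omega .
\end{equation}

A function is $c$-concave if it has the form $\psi^c(x):=\inf_y\frac12\sfd^2(x,y)-\psi(y)$. We write $y\in\partial^c\varphi(x)$ if $\varphi(x)+\varphi^c(y)=\frac12\sfd^2(x,y)$. If $\varphi$ is locally Lipschitz and $c$-concave, each $\partial^c\varphi(x)$ is non-empty, and $\partial^c\varphi(B)$ is compact for compact $B$ \cite[Section 2.1]{G}.

\subsection{Curvature conditions}
Let $K\in\R$, $N\in(1,\infty)$ and $n:=N-1$. Let $\sn=\sn_{K,N}$ and $\ct$ be as in the introduction, and let $R=R_{K,N}\in(0,\infty]$ be the first positive zero of $\sn$. For $t\in(0,1)$ put
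\[
\tau^{(t)}_{K,N}(\theta):=t^{\frac1N}\Big(\frac{\sn_{K,N}(t\theta)}{\sn_{K,N}(\theta)}\Big)^{\frac nN},\qquad
\sigma^{(t)}_{K,N}(\theta):=\frac{\sn_{K,N+1}(t\theta)}{\sn_{K,N+1}(\theta)}.
\]
Both equal $t$ at $\theta=0$. They equal $+\infty$ for $\theta\ge R_{K,N}$ and $\theta\ge R_{K,N+1}$ respectively.

\begin{definition}[Measure contraction property, \cite{Oh}]
$X$ is $\MCP(K,N)$ if for every $x_0\in X$ and every Borel set $B\subset B_R(x_0)$ of finite measure there is a measure $\ppi$ on the geodesics ending at $x_0$ such that
\begin{equation}\label{eq:mcp}
(\e_0)_\sharp\ppi=\mm|_B,\qquad(\e_t)_\sharp\big(\tau^{(1-t)}_{K,N}(\ell)^N\ppi\big)\le\mm\quad\forall t\in(0,1).
\end{equation}
\end{definition}
In this case ${\rm diam}\,X\le R$ and $\mm(X\setminus B_R(x_0))=0$ for all $x_0$ \cite[Section 4]{Oh}. So the restriction $B\subset B_R(x_0)$ can be dropped.

The $\CD(K,N)$ condition \cite{St} implies the following. Given probability measures $\mu_i=\rho_i\mm$, $i=0,1$, with bounded support, there are an optimal geodesic plan $\ppi$ and an optimal coupling ${\sf q}$ between them such that the density $\rho_t$ of the absolutely continuous part of $(\e_t)_\sharp\ppi$ satisfies, for $t\in(0,1)$,
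\[
\int\rho_t^{1-\frac1N}\,\d\mm\ge\int\tau^{(1-t)}_{K,N}(\sfd(x,y))\rho_0^{-\frac1N}(x)+\tau^{(t)}_{K,N}(\sfd(x,y))\rho_1^{-\frac1N}(y)\,\d{\sf q}(x,y).
\]
The weaker condition $\CD^*(K,N)$ of \cite{BS} has $\sigma$ in place of $\tau$. We use only one consequence, which follows from H\"older's inequality. Suppose that $\mu_i\le\mm/a_i$, and that every optimal coupling is concentrated on pairs whose distance lies in a compact interval $I$. Then, whenever $(\e_t)_\sharp\ppi$ is concentrated on a Borel set $Z$,
\begin{equation}\label{eq:bm}
\mm(Z)^{\frac1N}\ge a_0^{\frac1N}\min_I\tau^{(1-t)}_{K,N}+a_1^{\frac1N}\min_I\tau^{(t)}_{K,N},
\end{equation}
with $\sigma$ in place of $\tau$ under $\CD^*(K,N)$.

Call a pair $(K',\theta)$, with $0<\theta<R_{K',N}$, \emph{admissible} if \eqref{eq:bm} holds with $\tau_{K',N}$ whenever $I\subset(0,\theta]$. Under $\CD(K,N)$ we can take $K'=K$. Under $\CD^*(K,N)$ we can take any $K'<K$ and $\theta$ small, as observed in \cite{BS}. Indeed, uniformly in $t$,
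\[
\log\sigma^{(t)}_{K,N}(\theta)-\log\tau^{(t)}_{K',N}(\theta)=(1-t^2)\Big(\frac{K-K'}{6N}\theta^2+O(\theta^4)\Big).
\]

\subsection{The marriage theorem}
\begin{theorem}[Strassen]\label{thm:str}
Let $\nn_0,\nn_1$ be finite measures on compact metric spaces $Y,Z$, and let $\Gamma\subset Y\times Z$ be closed. Assume that for every compact $Z'\subset Z$
\[
\nn_1(Z')\le\nn_0\big(\{y:(y,z)\in\Gamma\text{ for some }z\in Z'\}\big).
\]
Then there is a measure on $\Gamma$ whose first marginal is at most $\nn_0$ and whose second marginal is $\nn_1$.
\end{theorem}
This is \cite[Theorem 11]{Str}, applied after adding to $Z$ an isolated point of mass $\nn_0(Y)-\nn_1(Z)$ related to all of $Y$.

\section{Laplacian and rays}\label{se:lap}
\subsection{Selecting an element of the Laplacian}
The Hahn--Banach theorem is used in \cite[Proposition 4.13]{G} to bound all elements of $\bd g$, starting from an inequality for $D^-f(\nabla g)$. Optimal transport gives only the weaker inequality for $D^+f(\nabla g)$, and this is the reason for infinitesimal strict convexity in \cite{G}. The weaker inequality is exactly what is needed to bound one element.

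\begin{lemma}[Selection]\label{le:sel}
Let $g$ be locally Lipschitz and $\beta$ a signed Radon measure on an open set $\Omega$. There is $\mu\in\bd g|_\Omega$ with $\mu\le\beta$ if and only if
\begin{equation}\label{eq:up}
T_g(f)\ge-\int f\,\d\beta\qquad\forall f\in\test\Omega,\ f\ge0.
\end{equation}
If moreover a signed Radon measure $\alpha\le\beta$ satisfies
\begin{equation}\label{eq:down}
T_g(-f)\ge\int f\,\d\alpha\qquad\forall f\in\test\Omega,\ f\ge0,
\end{equation}
then $\mu$ can be chosen with $\alpha\le\mu\le\beta$.
\end{lemma}
\begin{proof}
Necessity follows from \eqref{eq:deflap}. For the converse, define a sublinear functional $Q$ on $\test\Omega$. In the first case let $Q(f):=\int f\,\d\beta$ for $f\ge0$ and $Q(f):=+\infty$ otherwise. In the second let $Q(f):=\int f^+\d\beta-\int f^-\d\alpha$. By locality, $T_g(f)=T_g(f^+)+T_g(-f^-)$, so in both cases $T_g+Q\ge0$. Therefore
\[
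P(f):=\inf_{f'\in\test\Omega}T_g(f+f')+Q(f')
\]
is sublinear and satisfies $-T_g(-f)\le P(f)\le\min\{T_g(f),Q(-f)\}$.

Let $L\le P$ be linear. For $f\ge0$ we have $-L(f)\le Q(f)=\int f\,\d\beta$. Thus $f\mapsto L(f)+\int f\,\d\beta$ is a positive functional, given by a Radon measure $\nu\ge0$. The measure $\mu:=\beta-\nu$ represents $-L$, and $L\le T_g$ gives \eqref{eq:deflap}. In the second case, $L(f)\le Q(-f)=-\int f\,\d\alpha$ for $f\ge0$, that is, $\mu\ge\alpha$.
\end{proof}

\subsection{Stars and polar coordinates}
Let $E\subset X$ be closed and non-empty, and $u:=\sfd(\cdot,E)$. Define the closed partial order
\[
x\preceq y\quad\Longleftrightarrow\quad\sfd(x,y)=u(y)-u(x),
\]
and put $Z^-:=\{x:x\preceq y\text{ for some }y\in Z\}$. If $Z$ is compact, so is $Z^-$. If compact sets $Z_k$ decrease to $Z$, then $Z_k^-$ decrease to $Z^-$. A \emph{star} is a compact set $S$ with $S^-=S$.

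A \emph{ray} of length $\ell\in(0,\infty]$ is a 1-Lipschitz curve $\gamma:[0,\infty)\to X$, constant on $[\ell,\infty)$, with $u(\gamma_r)=\min\{r,\ell\}$. Every point outside $E$ is the endpoint of a ray. For $b\in(0,\infty]$, let $\mathcal R_b$ be the space of rays with $\ell\le b$, with the topology of locally uniform convergence. The function $\ell$ is continuous on it. By the Arzel\`a--Ascoli theorem, $\mathcal R_b$ is locally compact, and the rays meeting a given compact subset of $\{u>0\}$ form a compact set.

\begin{proposition}[Three forms of a Laplacian bound]\label{prop:three}
Let $\Omega:=\{0<u<b\}$ and let $h\in C^1(0,b)$ be positive. The following are equivalent.
\begin{itemize}
\item[i)] $\wg u=1$ a.e.\ on $\Omega$, and there is $\mu\in\bd u|_\Omega$ with $\mu\le\frac{h'}h(u)\,\mm$.
\item[ii)] For every star $S$ we have $u_\sharp(\mm|_{S\cap\Omega})=q\,h\,\mathcal L^1$ with $q$ non-increasing on $(0,b)$.
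\item[iii)] There is a Radon measure $\eta$ on $\mathcal R_b$ such that, for all Borel $f\ge0$,
\begin{equation}\label{eq:polar}
\int_\Omega f\,\d\mm=\int\!\!\int_0^{\ell(\gamma)}f(\gamma_r)h(r)\,\d r\,\d\eta(\gamma).
\end{equation}
\end{itemize}
Given $\eta$ as in iii), let $\nu$ be the image of $h(\ell)\,\eta|_{\{\ell<b\}}$ under the endpoint map. Then
\begin{equation}\label{eq:repr}
\frac{h'}h(u)\,\mm-\nu\in\bd u|_\Omega .
\end{equation}
Moreover, for every Lipschitz $f$, for $\eta$-a.e.\ $\gamma$ and a.e.\ $r\in(0,\ell(\gamma))$,
\begin{equation}\label{eq:along}
D^-f(\nabla u)(\gamma_r)\le(f\circ\gamma)'(r)\le D^+f(\nabla u)(\gamma_r).
\end{equation}
\end{proposition}
Formula \eqref{eq:polar} is akin to the decomposition of normal currents into curves \cite{PS}, which we do not use.
\begin{proof}
Put $\bar\mm:=\mm|_\Omega/h(u)$.

\noindent{\bf i) $\Rightarrow$ ii).} Let $S$ be a non-empty star and $v(x):=\max_{y\in S}u(y)-\sfd(x,y)$. Then $v$ is 1-Lipschitz and $v\le u$, with equality exactly on $S$. The functions $f_\eps:=(1-(u-v)/\eps)^+$ are Lipschitz, have compact support, and decrease to the indicator of $S$ as $\eps\downarrow0$. Since $u+\eps f_\eps=\max\{u,v+\eps\}$ is 1-Lipschitz, $D^+f_\eps(\nabla u)\le0$ a.e.\ on $\Omega$. For $0\le\psi\in C^1_c(0,b)$, formulas \eqref{eq:leib} and \eqref{eq:up} give
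\[
\int f_\eps\psi'(u)\,\d\mm\ge T_u(f_\eps\psi(u))\ge-\int f_\eps\psi(u)\frac{h'}h(u)\,\d\mm .
\]
Letting $\eps\downarrow0$ we get $\int_S(\psi h)'(u)\,\d\bar\mm\ge0$. So $u_\sharp(\bar\mm|_S)$ has non-positive distributional derivative, which is ii).

\noindent{\bf ii) $\Rightarrow$ iii).} For $t>0$ and a compact set $W\subset\{t<u<b\}$, let $W_t$ be the set of points $x$ such that $x\preceq y$ and $\sfd(x,y)=t$ for some $y\in W$. We claim that
\begin{equation}\label{eq:hall}
\bar\mm(W)\le\bar\mm(W_t).
\end{equation}
Cover $u(W)$ by finitely many disjoint intervals $I_i\subset(t,b)$ of length at most $\eps$, and let $S_i:=(W\cap u^{-1}(\overline{I_i}))^-$. By ii),
\[
\bar\mm(W\cap u^{-1}(I_i))\le\bar\mm(S_i\cap u^{-1}(I_i))\le\bar\mm(S_i\cap u^{-1}(I_i-t)).
\]
The sets on the right are disjoint. They lie in the compact set of points $x$ such that $x\preceq y$ and $|\sfd(x,y)-t|\le\eps$ for some $y\in W$. This set decreases to $W_t$ as $\eps\downarrow0$, and \eqref{eq:hall} follows.

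For $f\in C_c(\Omega)$, define $\hat f\in C_c(\mathcal R_b)$ by $\hat f(\gamma):=\int_0^{\ell(\gamma)}f(\gamma_r)\,\d r$. We next show that
\begin{equation}\label{eq:pos}
\hat f\ge0\quad\Longrightarrow\quad\int f\,\d\bar\mm\ge0.
\end{equation}
Let $2c:=\min_{\supp f}u$, $S:=(\supp f)^-$ and $S':=S\cap\{u\ge c\}$. For $x\in S\setminus E$, $y\in S'$ and $0<t<c$ put
\[
F(x):=\min\{\hat f(\gamma):\gamma\text{ ends at }x\},\qquad F_t(y):=\min\{F(x):x\preceq y,\ \sfd(x,y)=t\}.
\]
These functions are bounded, non-negative and lower semicontinuous, and $F=0$ outside $S'$. Prolonging a ray from $x$ to $y$ shows that
\[
F\le F_t+t(f+o(1))\qquad\text{uniformly on }S'\text{ as }t\downarrow0.
\]
If $z>0$ and $W\subset\{F_t>z\}$ is compact, then $W_t\subset\{F>z\}$. Hence \eqref{eq:hall} yields $\int_{S'}F_t\,\d\bar\mm\le\int_{S'}F\,\d\bar\mm$. Integrate the last display over $S'$, divide by $t$ and let $t\downarrow0$. This proves \eqref{eq:pos}.

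By \eqref{eq:pos}, $\hat f\mapsto\int f\,\d\bar\mm$ is a well defined positive linear functional on a subspace of $C_c(\mathcal R_b)$. Every element of $C_c(\mathcal R_b)$ is dominated by some $\hat f$, because on a compact set of rays $\ell$ is bounded away from $0$ and $\gamma_0$ is bounded. By M.~Riesz's extension theorem, the functional extends to a positive functional on $C_c(\mathcal R_b)$. The corresponding Radon measure $\eta$ satisfies \eqref{eq:polar}.

\noindent{\bf iii) $\Rightarrow$ i).} Let $0<r_1<r_2$ and $\eps>0$ with $r_2+\eps<b$, and let $\mathcal K$ be a compact set of rays with $\ell\ge r_2+\eps$. By \eqref{eq:polar}, the image of $\eta|_{\mathcal K}\otimes\mathcal L^1|_{[r_1,r_2]}$ under $(\gamma,r)\mapsto(t\mapsto\gamma_{r+\eps t})$ is a test plan. Apply \eqref{eq:ug} to countably many such plans and use Lebesgue's differentiation theorem. For every Lipschitz $g$ we get
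\[
|(g\circ\gamma)'(r)|\le\wg g(\gamma_r)\qquad\text{for $\eta$-a.e.\ $\gamma$ and a.e.\ }r\in(0,\ell(\gamma)).
\]
The choice $g=u$ gives $\wg u=1$ on $\Omega$. The choice $g=u+\eps f$ with $\eps\in\mathbb Q$ gives \eqref{eq:along}. For $f\in\test\Omega$, integration by parts on each ray gives
\[
-\int\!\!\int_0^{\ell}(f\circ\gamma)'h\,\d r\,\d\eta=\int f\,\frac{h'}h(u)\,\d\mm-\int f\,\d\nu .
\]
With \eqref{eq:along} and \eqref{eq:polar}, this proves \eqref{eq:repr}.
\end{proof}

When these conditions hold, we define the \emph{level measures}
\begin{equation}\label{eq:level}
\mm_r:=h(r)\,(\e_r)_\sharp\big(\eta|_{\{\ell>r\}}\big),\qquad0<r<b.
\end{equation}
The measure $\mm_r$ is concentrated on $\{u=r\}$, and $\mm|_\Omega=\int_0^b\mm_r\,\d r$. By dominated convergence, $r\mapsto\mm_r$ is right continuous in duality with $C_c(X)$. So $\mm_r$ is the limit of $\eps^{-1}\mm|_{\{r\le u\le r+\eps\}}$ as $\eps\downarrow0$, and does not depend on $h$ or $\eta$. It also follows that, if compact sets $C_\eps$ decrease to $C$ as $\eps\downarrow0$,
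\begin{equation}\label{eq:usc}
\limsup_{\eps\downarrow0}\frac1\eps\,\mm\big(C_\eps\cap\{r\le u\le r+\eps\}\big)\le\mm_r(C).
\end{equation}
Finally, \eqref{eq:level} shows that
\begin{equation}\label{eq:mono}
r\mapsto\mm_r(S)/h(r)\quad\text{is non-increasing for every star }S.
\end{equation}

\section{Comparison estimates}\label{se:comp}
\subsection{Contraction towards a compact set}
We first replace the point $x_0$ in \eqref{eq:mcp} by a general target. Approximation by finite targets is a familiar device, see for instance \cite{CH}. A rule for breaking ties makes it work in the presence of branching.

\begin{lemma}\label{le:plan}
Let $X$ be $\MCP(K,N)$, let $B,Y\subset X$ be compact and non-empty, and let $\psi\in C(Y)$. Then there is a measure $\ppi$ satisfying \eqref{eq:mcp} and concentrated on geodesics $\gamma$ such that $\gamma_1$ minimizes $\frac12\sfd^2(\gamma_0,\cdot)-\psi$ over $Y$. Moreover $\ell<R$ $\ppi$-a.e.
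\end{lemma}
\begin{proof}
Suppose first that $Y=\{y_1,\dots,y_k\}$. For $t\in[0,1)$, let $Z_i^t$ be the Borel set of points $z$ for which $i$ is the \emph{least} index $j$ minimizing
\[
c^t_j(z):=\frac{\sfd^2(z,y_j)}{2(1-t)}-\psi(y_j).
\]
Let $\gamma$ be a geodesic from $x\in Z_i^0$ to $y_i$. For $t\in(0,1)$, the triangle inequality gives
\[
c_j^t(\gamma_t)\ge c_j^0(x)-\frac{\sfd^2(x,\gamma_t)}{2t}\qquad\text{for all }j,
\]
with equality for $j=i$. Hence $\gamma_t\in Z_i^t$. Let $\ppi_i$ be given by \eqref{eq:mcp} for the set $B\cap Z_i^0$ and the point $y_i$. The sets $Z_i^t$ are disjoint for each $t$, so $\sum_i\ppi_i$ has the required properties.

In general, take increasing finite sets with dense union in $Y$. The corresponding measures live on the compact set of geodesics from $B$ to $Y$, so a subsequence converges weakly. The minimality of $\gamma_1$ passes to the limit by continuity of $\psi$. So does \eqref{eq:mcp}, because $\tau^{(1-t)}_{K,N}$ is lower semicontinuous. Finally, \eqref{eq:mcp} makes $\tau^{(1-t)}_{K,N}(\ell)^N$ integrable, whence $\ell<R$ a.e.
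\end{proof}

\subsection{Bounds from above}
Put $G(\theta):=1+n\theta\ct(\theta)$ for $0<\theta<R$, and $G(0):=N$. This is the function $N\tilde\tau_{K,N}$ of \cite{G}. Differentiating a contraction inequality at $t=0$, as we now do, is the method of \cite{KS} and \cite{G}.

\begin{theorem}[Comparison for $c$-concave functions]\label{thm:cc}
Let $X$ be $\MCP(K,N)$ and let $\varphi:X\to\R$ be locally Lipschitz and $c$-concave. Then $\wg\varphi<R$ a.e., $G(\wg\varphi)\in L^1_{\rm loc}(\mm)$, and there is $\mu\in\bd\varphi$ with
\[
\mu\le G(\wg\varphi)\,\mm .
\]
\end{theorem}
\begin{proof}
Fix $0\le f\in\test X$, not identically zero. Let $B:=\supp f$, $Y:=\partial^c\varphi(B)$ and $\psi:=\varphi^c|_Y$. The function $\psi$ is continuous, because it equals $\min_{x\in B}\frac12\sfd^2(x,\cdot)-\varphi(x)$ on $Y$. Lemma \ref{le:plan} gives a plan $\ppi$ with $\gamma_1\in\partial^c\varphi(\gamma_0)$ a.e. By \eqref{eq:mcp}, its restriction to the time interval $[0,\frac12]$ is a test plan.

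For $\ppi$-a.e.\ $\gamma$ and all $z$ we have $\varphi(z)-\varphi(\gamma_0)\le\frac12\sfd^2(z,\gamma_1)-\frac12\ell^2$. Letting $z\to\gamma_0$ shows that the ascending slope of $\varphi$ at $\gamma_0$ is at most $\ell$. Taking $z=\gamma_t$ gives
\begin{equation}\label{eq:decr}
\frac{\varphi(\gamma_0)-\varphi(\gamma_t)}t\ge\Big(1-\frac t2\Big)\ell^2 .
\end{equation}
With \eqref{eq:ug} and \eqref{eq:l1}, these two facts yield $\wg\varphi(\gamma_0)=\ell<R$ for $\ppi$-a.e.\ $\gamma$. Now apply \eqref{eq:ug} and \eqref{eq:l1} to $\varphi+\eps f$ and subtract \eqref{eq:decr}. For $\eps>0$ we get
\[
\limsup_{t\downarrow0}\int\frac{f(\gamma_0)-f(\gamma_t)}t\,\d\ppi\le\int_B\wg\varphi\,\frac{\wg{(\varphi+\eps f)}-\wg\varphi}\eps\,\d\mm .
\]
The right-hand side tends to $T_\varphi(f)$ as $\eps\downarrow0$. On the other hand, \eqref{eq:mcp} gives
\[
0\le\int\frac{f(\gamma_0)-f(\gamma_t)}t\,\d\ppi+\int f(\gamma_t)\frac{1-\tau^{(1-t)}_{K,N}(\ell)^N}t\,\d\ppi .
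\]
The last fraction tends to $G(\ell)$ as $t\downarrow0$. It is uniformly bounded above, since $\ell$ is bounded and $\tau_{K,N}\ge\tau_{\min\{K,0\},N}$. By Fatou's lemma,
\[
0\le T_\varphi(f)+\int f\,G(\wg\varphi)\,\d\mm .
\]
As $G(\wg\varphi)$ is locally bounded above, this inequality shows that it is locally integrable. Lemma \ref{le:sel} concludes the proof.
\end{proof}

\begin{theorem}[Laplacian comparison is equivalent to $\MCP$]\label{thm:main}
The following are equivalent.
\begin{itemize}
\item[a)] $X$ is $\MCP(K,N)$.
\item[b)] For every non-empty closed set $E$, the function $u=\sfd(\cdot,E)$ satisfies $\wg u=1$ a.e.\ on $\Omega:=\{0<u<R\}$, and there is $\mu\in\bd u|_\Omega$ with $\mu\le(N-1)\ct(u)\,\mm$.
\item[c)] The conclusion of b) holds whenever $E$ is a point.
\end{itemize}
\end{theorem}
\begin{proof}
We use Proposition \ref{prop:three} with $b=R$ and $h=\sn^n$. Put $\omega(r):=r\,h(r)$, so that $\tau^{(t)}_{K,N}(r)^N=\omega(tr)/\omega(r)$.

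\noindent{\bf a) $\Rightarrow$ b).} Let $S$ be a star and $\vartheta:=u_\sharp(\mm|_{S\cap\Omega})/\omega$. For a compact interval $I\subset(0,R)$, apply Lemma \ref{le:plan} with $B=S\cap u^{-1}(I)$, $Y=S\cap E$ and $\psi=0$. All nearest points in $E$ of points of $S$ belong to $Y$. Hence $\ppi$-a.e.\ geodesic stays in $S$ and satisfies $u(\gamma_t)=(1-t)u(\gamma_0)=(1-t)\ell$. So \eqref{eq:mcp} gives
\begin{equation}\label{eq:dil}
\vartheta(I)\le\vartheta(tI)\qquad\forall t\in(0,1).
\end{equation}
In the variable $\log r$, this says that $\vartheta$ has non-positive distributional derivative. Thus $\vartheta=q(r)\,\d r/r$ with $q$ non-increasing, which is condition ii) of Proposition \ref{prop:three}.

\noindent{\bf b) $\Rightarrow$ c)} is obvious.

\noindent{\bf c) $\Rightarrow$ a).} Take $\eta$ as in \eqref{eq:polar} for $E=\{x_0\}$, and let $B\subset B_R(x_0)$ be Borel. Restrict $h(r)\,\d r\,\d\eta(\gamma)$ to $\{r<\ell(\gamma),\ \gamma_r\in B\}$ and push it forward by $(r,\gamma)\mapsto(t\mapsto\gamma_{(1-t)r})$. Add the mass $\mm(B\cap\{x_0\})$ on the constant geodesic at $x_0$. The resulting measure $\ppi$ satisfies $(\e_0)_\sharp\ppi=\mm|_B$. For Borel $f\ge0$,
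\begin{align*}
\int f(\gamma_t)\,\tau^{(1-t)}_{K,N}(\ell)^N\d\ppi&\le\int\!\!\int_0^{\ell}f(\gamma_{(1-t)r})\,(1-t)\,h((1-t)r)\,\d r\,\d\eta+f(x_0)\mm(\{x_0\})\\
&\le\int f\,\d\mm .\qedhere
\end{align*}
\end{proof}

\begin{remark}[Optimality]
By Section \ref{se:example}, `there is $\mu$' cannot be replaced by `for all $\mu$'. The condition $\wg u=1$ is needed in c): if $\mm$ is concentrated on a countable dense set, all weak gradients vanish and $0\in\bd u$. On infinitesimally strictly convex spaces the Laplacian has at most one element, so Theorem \ref{thm:cc} contains \cite[Theorem 5.14]{G}.
\end{remark}

\subsection{The bound from below}
For $u=\sfd(\cdot,E)$ put
\[
\varrho(x):=\sup\{\sfd(x,y):x\preceq y\}\in[0,\infty],\qquad{\rm Cut}:=\{\varrho=0\}.
\]
If $K\le0$, we define $\ct(\infty)$ as a limit.

\begin{theorem}[Two-sided comparison]\label{thm:two}
Let $X$ be $\MCP(K,N)$ and $\Omega:=\{0<u<R\}$. Then $\mm(\Omega\cap{\rm Cut})=0$, and there is $\mu\in\bd u|_\Omega$ such that
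\[
\mu\le n\ct(u)\,\mm\quad\text{on }\Omega,\qquad\quad\mu\ge-n\ct(\varrho)\,\mm\quad\text{on }\Omega\setminus{\rm Cut}.
\]
In particular, the singular part of $\mu$ is non-positive and concentrated on ${\rm Cut}$.
\end{theorem}
\begin{proof}
Let $h=\sn^n$, and let $\eta,\nu$ be as in Proposition \ref{prop:three}. Put $\beta:=n\ct(u)\mm$ and $\mu_0:=\beta-\nu\in\bd u|_\Omega$. The first claim follows from \eqref{eq:polar}. The function $U:=u+\varrho$ is upper semicontinuous, non-increasing for $\preceq$, and at most $R$. The last property gives $-\ct(\varrho)\le\ct(u)$ on $\Omega\setminus{\rm Cut}$. Let $\Omega_0:=\emptyset$, $\Omega_k:=\Omega\cap\{\varrho>1/k\}$ for $k\ge1$, and
\[
\alpha_k:=\mu_0|_{\Omega\setminus\Omega_k}-n\ct(\varrho)\,\mm|_{\Omega_k}.
\]
These are signed Radon measures on $\Omega$, with
\begin{equation}\label{eq:alpha}
\alpha_k\le\beta,\qquad\alpha_k\le\alpha_{k-1}+\nu|_{\Omega_k\setminus\Omega_{k-1}} .
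\end{equation}

\noindent{\bf Step 1: $\alpha_k$ satisfies \eqref{eq:down} for $g=u$.} Fix $0\le f\in\test\Omega$. Let $\chi:\R\to[0,1]$ be $C^1$ and non-decreasing, zero on $(-\infty,1/k]$ and equal to $1$ near $+\infty$. Let $U_\eps$ be the largest multiple of $\eps$ not exceeding $\min\{U,1/\eps\}$, and put $\varrho_\eps:=U_\eps-u$.

Along a ray, $U_\eps$ is a non-increasing step function. So $r\mapsto1-\chi(\varrho_\eps(\gamma_r))$ has only upward jumps, and derivative $\chi'(\varrho_\eps(\gamma_r))$ between them. By \eqref{eq:along} and integration by parts along the rays of $\eta$,
\begin{equation}\label{eq:p1}
\int(1-\chi(\varrho_\eps))D^+(-f)(\nabla u)\,\d\mm\ge\int f\,(1-\chi(\varrho_\eps))\,\d\mu_0+\int f\chi'(\varrho_\eps)\,\d\mm .
\end{equation}

Next, let $c$ be such that $C:=\{U_\eps=c,\ 0<u<c\}$ is non-empty, and put $\tilde u:=\sfd(\cdot,\{u\ge c\})$. We have $\tilde u\ge c-u$. By properness, equality holds at a point with $u<c$ exactly when $U\ge c$ there. In particular $\tilde u=c-u=\varrho_\eps\in(0,R)$ on $C$.

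Suppose that a ray of $\tilde u$ passes through $x\in C$, and let $z$ be an earlier point of it with $\tilde u(z)>0$. Then
\[
\tilde u(z)=c-u(x)-\sfd(x,z)\le c-u(z)\le\tilde u(z).
\]
Thus $x\preceq z$ and $U(z)\ge c$, and so $z\in C$. Hence each ray of $\tilde u$ lies in $C$ during an initial interval of times, possibly empty. By locality, $D^+(-f)(\nabla u)=D^+f(\nabla\tilde u)$ a.e.\ on $C$. Apply \eqref{eq:polar} and \eqref{eq:along} to $\tilde u$, and integrate $\chi h\,(f\circ\gamma)'$ by parts over these initial intervals. The boundary term is non-negative, so
\[
\int_C\chi(\varrho_\eps)D^+(-f)(\nabla u)\,\d\mm\ge-\int_Cf\,(\chi'+n\chi\ct)(\varrho_\eps)\,\d\mm .
\]
The sets $C$ partition $\Omega\cap\{\varrho_\eps>0\}$. Summing over $c$ and adding \eqref{eq:p1}, we obtain
\[
T_u(-f)\ge\int f\,(1-\chi(\varrho_\eps))\,\d\mu_0-n\int f\,(\chi\ct)(\varrho_\eps)\,\d\mm .
\]
Let $\eps\downarrow0$, and then let $\chi$ increase to the indicator of $(1/k,\infty]$. Dominated convergence gives the claim.

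\noindent{\bf Step 2: passage to the limit.} We have $\alpha_0=\mu_0$. Suppose that $\mu_{k-1}\in\bd u|_\Omega$ satisfies $\alpha_{k-1}\le\mu_{k-1}\le\beta$. The measure $\mu_{k-1}\vee\alpha_k$ satisfies \eqref{eq:up}. So Lemma \ref{le:sel} gives $\mu_k\in\bd u|_\Omega$ with $\alpha_k\le\mu_k\le\mu_{k-1}\vee\alpha_k$. By \eqref{eq:alpha}, $\mu_k\le\beta$, and the sequence $\mu_k-\nu|_{\Omega_k}$ is non-increasing. By \eqref{eq:deflap}, its integrals against any non-negative test function are bounded below. Therefore $\mu_k$ converges in total variation on compact subsets of $\Omega$. The limit $\mu$ belongs to $\bd u|_\Omega$, is at most $\beta$, and is at least $-n\ct(\varrho)\mm$ on each $\Omega_k$.
\end{proof}

\section{Mean curvature comparison}\label{se:mean}
In this section $X$ is $\CD^*(K,N)$ and $u=\sfd(\cdot,E)$.

\subsection{An inequality between three level sets}
A non-sharp estimate suffices to construct the level measures. Put $\hat h:=\sn_{K,N+1}^N$ and $\hat R:=R_{K,N+1}$.

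\begin{lemma}\label{le:rough}
$X$ is $\MCP(K,N+1)$.
\end{lemma}
\begin{proof}
Let $E=\{x_0\}$, let $S$ be a star and $I\subset(0,\hat R)$ a compact interval, and put $W:=S\cap u^{-1}(I)$. If $\mm(W)>0$, apply \eqref{eq:bm}, with $\sigma$, to the normalized restrictions of $\mm$ to $\overline{B_\eps(x_0)}$ and to $W$. The compact sets of $t$-intermediate points decrease, as $\eps\downarrow0$, to a subset of $S\cap u^{-1}(tI)$. Hence, with $\omega(r):=r\hat h(r)$,
\[
\mm(S\cap u^{-1}(tI))\ge\mm(W)\min_I\big(\sigma_{K,N}^{(t)}\big)^N\ge\mm(W)\min_{r\in I}\frac{\omega(tr)}{\omega(r)}.
\]
By monotone approximation the same holds for half-open intervals. Subdividing $I$, we obtain \eqref{eq:dil} for $\vartheta=u_\sharp(\mm|_S)/\omega$. As before, this is condition ii) of Proposition \ref{prop:three} for $\hat h$. Conclude by the implication c) $\Rightarrow$ a) of Theorem \ref{thm:main}.
\end{proof}

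Thus, for any $E$, the level measures $\mm_r$ exist for $0<r<\hat R$ and satisfy \eqref{eq:mono} with $\hat h$. Put $\mm_r:=0$ for $r\ge\hat R$, so that $\mm|_{\{u>0\}}=\int_0^\infty\mm_r\,\d r$.

In Section \ref{se:iso} we shall also need a measure at level $0$. So fix a 1-Lipschitz function $w$ with $w^+=u$; in this section $w=u$ would do.

\begin{definition}
A Radon measure $\nn$ concentrated on $\{w=r\}$ \emph{extends upward} (resp.\ \emph{downward}) if $\nn=(\e_0)_\sharp\zeta$, where $\zeta$ is a measure on unit speed geodesics $\gamma:[0,\ell]\to X$ with $\ell>0$ and $w(\gamma_s)=r+s$ (resp.\ $r-s$), such that
\[
\int_0^\eps(\e_s)_\sharp\big(\zeta|_{\{\ell>s\}}\big)\,\d s\le(1+o(1))\,\mm\qquad\text{as }\eps\downarrow0.
\]
\end{definition}
By \eqref{eq:level}, each $\mm_r$ with $r>0$ extends in both directions: follow the rays of $\hat h(r)\eta|_{\{\ell>r\}}$ for a short time, forward or backward from level $r$. Whenever the level $0$ occurs below, $\mm_0$ is a given measure on $\{w=0\}$ which extends downward.

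For $0\le r<s$ define
\[
\lambda(r,s):=\inf\{\Lambda>0:\ \mm_s(S)\le\Lambda^n\,\mm_r(S)\text{ for all stars }S\}.
\]
By \eqref{eq:mono}, $\lambda(r,s)<\infty$ if $r>0$. Clearly $\lambda(r,s)\le\lambda(r,r')\lambda(r',s)$ for $r<r'<s$, when the factors are finite.

In the next proof, the thickening of level sets with optimized widths is borrowed from \cite{Ca,CM17}, where it is carried out on bundles of disjoint rays. Here the marriage theorem supplies the coupling, and we only need to know that intermediate points stay in a given star.

\begin{proposition}[Three levels]\label{prop:levels}
Let $(K',\theta)$ be admissible, and let $0\le r_0<r<r_1$ with $r_1-r_0<\theta$. Put
\[
\sigma_0:=\frac{\sn_{K',N}(r_1-r)}{\sn_{K',N}(r_1-r_0)},\qquad\sigma_1:=\frac{\sn_{K',N}(r-r_0)}{\sn_{K',N}(r_1-r_0)}.
\]
If $\Lambda\in(0,\infty)$ and $\lambda(r_0,r_1)\le\Lambda$, then
\[
\lambda(r,r_1)\le\Big(\frac{\sigma_0}\Lambda+\sigma_1\Big)^{-1}.
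\]
\end{proposition}
\begin{proof}
Let $S$ be a star with $a_1:=\mm_{r_1}(S)>0$. Put $Z:=S\cap\{u=r_1\}$ and $a_0:=a_1/\Lambda^n$. We must show that
\[
\mm_r(S)\ge(A_0+A_1)^n,\qquad\text{where }A_i:=\sigma_ia_i^{1/n}.
\]
Let $t:=(r-r_0)/(r_1-r_0)$, $\kappa_0:=A_0/(1-t)$ and $\kappa_1:=A_1/t$.

\noindent{\bf Step 1: a coupling.} For compact $Z'\subset Z$ we have $\mm_{r_1}(Z')\le\Lambda^n\mm_{r_0}((Z')^-)$. By Theorem \ref{thm:str}, there is a probability measure $\Pi$ on pairs $x\preceq y$, with $w(x)=r_0$ and $y\in Z$, whose marginals are at most $\mm_{r_0}/a_0$ and $\mm_{r_1}/a_1$.

\noindent{\bf Step 2: thickening.} Let $\zeta^0$ extend $\mm_{r_0}$ downward and let $\zeta^1$ extend $\mm_{r_1}$ upward. Disintegrate them with respect to $\e_0$, and choose a random pair of geodesics $(\gamma^0,\gamma^1)$ with law $\int\zeta^0_x\otimes\zeta^1_y\,\d\Pi(x,y)$. The law of $\gamma^i$ is at most $\zeta^i/a_i$. Condition on the event $\{\ell(\gamma^i)>\eps\kappa_i,\ i=0,1\}$, whose probability tends to $1$ as $\eps\downarrow0$. Take $s$ independent and uniform in $[0,1]$, and put
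\[
x_\eps:=\gamma^0_{\eps\kappa_0(1-s)},\qquad y_\eps:=\gamma^1_{\eps\kappa_1s}.
\]
Their laws $\mu_0^\eps,\mu_1^\eps$ have compact support and satisfy
\[
\mu_i^\eps\le\frac{1+o(1)}{\eps\kappa_ia_i}\,\mm .
\]
Moreover $\sfd(x_\eps,y_\eps)=w(y_\eps)-w(x_\eps)$, and
\begin{equation}\label{eq:graph}
\big(w(x_\eps),w(y_\eps)\big)=\big(r_0-\eps\kappa_0(1-s),\ r_1+\eps\kappa_1s\big).
\end{equation}

\noindent{\bf Step 3: all optimal plans follow the order.} The coupling \eqref{eq:graph} is monotone, so it is the unique optimal coupling of $w_\sharp\mu_0^\eps$ and $w_\sharp\mu_1^\eps$ on $\R$. If ${\sf q}$ is any optimal coupling of $\mu_0^\eps$ and $\mu_1^\eps$, then
\[
W_2^2(w_\sharp\mu_0^\eps,w_\sharp\mu_1^\eps)\le\int|w(y)-w(x)|^2\,\d{\sf q}\le\int\sfd^2\,\d{\sf q}\le\mathbb E\,\sfd^2(x_\eps,y_\eps)=W_2^2(w_\sharp\mu_0^\eps,w_\sharp\mu_1^\eps).
\]
So for ${\sf q}$-a.e.\ $(x,y)$ we have $\sfd(x,y)=w(y)-w(x)$, and $(w(x),w(y))$ has the form \eqref{eq:graph} for some $s\in[0,1]$. In particular $\sfd(x,y)=r_1-r_0+O(\eps)$.

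Define $t_\eps$ by $(1-t_\eps)(r_0-\eps\kappa_0)+t_\eps r_1=r$, so that $t_\eps\to t$. Let $Z_\eps$ be the closed $\eps\kappa_1$-neighborhood of $Z$. By what we have just seen, every optimal geodesic plan is concentrated at time $t_\eps$ on
\[
M_\eps:=Z_\eps^-\cap\big\{r\le u\le r+\eps\big((1-t_\eps)\kappa_0+t_\eps\kappa_1\big)\big\}.
\]

\noindent{\bf Step 4: conclusion.} Since $Z_\eps^-$ decreases to $Z^-\subset S$, estimate \eqref{eq:usc} gives
\[
\limsup_{\eps\downarrow0}\eps^{-1}\mm(M_\eps)\le(A_0+A_1)\,\mm_r(S).
\]
On the other hand, admissibility gives
\[
\liminf_{\eps\downarrow0}\big(\eps^{-1}\mm(M_\eps)\big)^{\frac1N}\ge\big((1-t)\kappa_0a_0\sigma_0^n\big)^{\frac1N}+\big(t\kappa_1a_1\sigma_1^n\big)^{\frac1N}=A_0+A_1 .
\]
Together these yield $\mm_r(S)\ge(A_0+A_1)^n$.
\end{proof}

\subsection{Propagation of Laplacian bounds}
\begin{proposition}\label{prop:prop}
Let $(K',\theta)$ be admissible, and let $0\le r_0<r_1$ with $r_1-r_0<\theta$. Let $j$ be a solution of $j''+\frac{K'}nj=0$ which is positive on $[r_0,r_1]$, and let $b\in(r_1,\infty]$ be its next zero. If $\lambda(r_0,r_1)\le j(r_1)/j(r_0)$, then $u\le b$ on $X$, and
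\[
\lambda(r,s)\le\frac{j(s)}{j(r)}\qquad\text{whenever }r_0\le r<s<b\text{ and }s\ge r_1.
\]
\end{proposition}
\begin{proof}
Call a pair $r<s$ in $[r_0,b)$ \emph{good} if $\lambda(r,s)\le j(s)/j(r)$. Let $r<r'<s$ be points of $[r_0,b)$. If $s-r<\theta$, let $\sigma_0,\sigma_1$ be the coefficients of this triple, so that $j(r')=\sigma_0j(r)+\sigma_1j(s)$. We have three rules.
\begin{itemize}
\item[1)] \emph{If $(r,r')$ and $(r',s)$ are good, so is $(r,s)$.} This is submultiplicativity.
\item[2)] \emph{If $s-r<\theta$ and $(r,s)$ is good, so is $(r',s)$.} This is Proposition \ref{prop:levels} with $\Lambda=j(s)/j(r)$.
\item[3)] \emph{If $s-r<\theta$ and $(r,r')$ is good, so is $(r,s)$.} Indeed, $\Lambda:=\lambda(r,s)\le\lambda(r,r')\lambda(r',s)$ is finite, and we may assume it positive. Proposition \ref{prop:levels} gives $\Lambda\le\lambda(r,r')(\sigma_0/\Lambda+\sigma_1)^{-1}$, that is,
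\[
\sigma_0+\sigma_1\Lambda\le\lambda(r,r')\le\frac{j(r')}{j(r)}=\sigma_0+\sigma_1\frac{j(s)}{j(r)}.
\]
\end{itemize}
Let $\mathcal S$ be the set of $s\in[r_1,b)$ such that $(r,s)$ is good for all $r\in[r_0,s)$. By 2), $r_1\in\mathcal S$. Let $s\in\mathcal S$ and $s<s'<\min\{b,s+\theta/2\}$, and pick $r^*\in[r_0,s)$ with $s-r^*<\theta/2$. By 3), $(r^*,s')$ is good. By 2), so is $(r,s')$ for all $r\in[r^*,s')$. By 1), it follows that $s'\in\mathcal S$. Hence $\mathcal S=[r_1,b)$.

If $b<\hat R$, then $\mm_s(S)\to0$ as $s\uparrow b$, for every star $S$. By \eqref{eq:mono}, $\mm_s=0$ for all $s\ge b$. This is also true if $b\ge\hat R$. So the open set $\{u>b\}$ is negligible, hence empty.
\end{proof}

For $H\in\R$, let $j_H$ solve $j''+\frac Knj=0$ with $j(0)=1$ and $j'(0)=H/n$. Put $j_{+\infty}:=\sn$. Let $b_H\in(0,\infty]$ be the first positive zero of $j_H$.

\begin{theorem}[Mean curvature comparison]\label{thm:mean}
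Let $X$ be $\CD^*(K,N)$, let $E$ be closed and non-empty, $u=\sfd(\cdot,E)$, and $H\in\R\cup\{+\infty\}$. If $H$ is finite, assume that for every $H'>H$ there are $\delta>0$ and an element of $\bd u|_{\{0<u<\delta\}}$ which is at most $H'\mm$. Then $u\le b_H$ on $X$, and there is $\mu\in\bd u|_{\{0<u<b_H\}}$ with
\[
\mu\le(N-1)\frac{j_H'}{j_H}(u)\,\mm .
\]
In particular, every $\CD^*(K,N)$ space is $\MCP(K,N)$, and Theorems \ref{thm:cc} and \ref{thm:two} apply to it.
\end{theorem}
\begin{proof}
By Lemma \ref{le:rough}, $\wg u=1$ a.e.\ outside $E$. Fix an admissible pair $(K',\theta)$ with $K'<K$.

Suppose that $H$ is finite, and let $H<H'<H''$. Proposition \ref{prop:three} and \eqref{eq:mono}, with $h(r)=e^{H'r}$, give $\lambda(r_0,r_1)\le e^{H'(r_1-r_0)/n}$ for all small $0<r_0<r_1$. Let $j$ solve $j''+\frac{K'}nj=0$ with $j(0)=1$ and $j'(0)=H''/n$, and let $b$ be its first positive zero. Near $0$ we have $nj'/j>H'$, so Proposition \ref{prop:prop} applies for all small $0<r_0<r_1$. It gives $u\le b$, and $\lambda(r,s)\le j(s)/j(r)$ for $0<r<s<b$. Now let $H''\downarrow H$ and $K'\uparrow K$.

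Suppose that $H=+\infty$. Take $j:=\sn_{K',N}(\cdot-r_*)$ with $r_*>0$ small, and fix $r_1>r_*$ close to $r_*$. As $r_0\downarrow r_*$, the ratio $j(r_1)/j(r_0)$ tends to $\infty$, while $\lambda(r_0,r_1)$ stays bounded by \eqref{eq:mono}. So Proposition \ref{prop:prop} gives $u\le r_*+R_{K',N}$, and $\lambda(r,s)\le j(s)/j(r)$ for $r_*<r<s<r_*+R_{K',N}$. Now let $r_*\downarrow0$ and $K'\uparrow K$.

In both cases we find that $u\le b_H$, and that $\mm_r(S)/j_H(r)^n$ is non-increasing on $(0,b_H)$ for every star $S$. This is condition ii) of Proposition \ref{prop:three} for $h=j_H^n$. The last assertion follows from the case $H=+\infty$ and Theorem \ref{thm:main}.
\end{proof}

Equality holds on the closure of $(0,b_H)$ with the measure $j_H^n\mathcal L^1$ and $E=\{0\}$. For $\CD^*(K,N)$ spaces, Theorem \ref{thm:mean} also replaces the non-sharp coefficient of \cite[Remark 5.17]{G} by the sharp one.

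\section{The isoperimetric inequality}\label{se:iso}
For a Borel set $A$, put $A^\delta:=\{\sfd(\cdot,A)<\delta\}$ and
\[
\mm^+(A):=\liminf_{\delta\downarrow0}\frac{\mm(A^\delta)-\mm(A)}\delta .
\]
For $v\in(0,1)$ and $D<\infty$, let $\I_{K,N,D}(v)$ be the infimum of $j(x)^n$ over all $x_-<x<x_+$ with $x_+-x_-\le D$, and all solutions of $j''+\frac Knj=0$ which are positive on $(x_-,x_+)$ and satisfy
\[
\int_{x_-}^xj^n=v,\qquad\int_x^{x_+}j^n=1-v .
\]
These weighted intervals are $\CD(K,N)$ spaces, so the bound below is sharp. It therefore coincides with the sharp bound of \cite{Mi,CM17}. For $K>0$, $D=R$ and $N$ an integer, it is the isoperimetric profile of the round $N$-sphere of Ricci curvature $K$.

Shrinking the interval and rescaling $j$ shows the following. If $j$ is a solution, positive on an interval $(x_-,x_+)\ni x$ of length at most $D$, and $c>0$, then
\begin{equation}\label{eq:trim}
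\int_{x_-}^xj^n\ge cv\quad\text{and}\quad\int_x^{x_+}j^n\ge c(1-v)\qquad\Longrightarrow\qquad j(x)^n\ge c\,\I_{K,N,D}(v).
\end{equation}

\begin{theorem}[L\'evy--Gromov--Milman inequality]\label{thm:iso}
Let $X$ be a $\CD(K,N)$ space with $\mm(X)=1$ and diameter at most $D<\infty$. Then every Borel set $A_0$ with $v:=\mm(A_0)\in(0,1)$ satisfies
\[
\mm^+(A_0)\ge\I_{K,N,D}(v).
\]
If $K>0$, the same holds on $\CD^*(K,N)$ spaces.
\end{theorem}
\begin{proof}
Let $(K',\theta)$ be admissible and $0<\delta<\theta$. We shall prove that
\begin{equation}\label{eq:goal}
\mm(A_0^\delta)-v\ge\delta\,\I_{K',N,D}(v)\,\frac{1-\mm(A_0^\delta)}{1-v}.
\end{equation}
Letting $\delta\downarrow0$ then gives $\mm^+(A_0)\ge\I_{K',N,D}(v)$. Under $\CD(K,N)$ we take $K'=K$. Under $\CD^*(K,N)$ with $K>0$ we let $K'\uparrow K$, noting that $\I_{K',N,D}\ge\sqrt{K'/K}\,\I_{K,N,D}$ by scaling.

Put $B_0:=X\setminus A_0^\delta$. We may assume that $\mm(B_0)>0$.

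\noindent{\bf Step 1: an extremal pair.} Fix $0<\xi<\min\{v,\mm(B_0)\}$. Put $\Psi(a):=-\xi e^{-M(a-v)}$, with $M:=\xi^{-1}\log(1+1/\xi)$. Maximize
\[
\mm(B)+\Psi(\mm(A))
\]
over pairs of compact sets $A,B$ at distance at least $\delta$. A maximizer exists, because $X$ is compact and $\mm$ is upper semicontinuous under Hausdorff convergence. Comparison with $(\overline{A_0},B_0)$ gives
\begin{equation}\label{eq:near}
\mm(B)\ge\mm(B_0)-\xi>0,\qquad\mm(A)\ge v-\xi>0.
\end{equation}
Enlarging first $B$ and then $A$, we may assume that
\[
B=\{u\ge\delta\},\quad A=\{\tilde u\ge\delta\},\qquad\text{where }u:=\sfd(\cdot,A),\ \tilde u:=\sfd(\cdot,B).
\]
Let $\mm_r$ and $\tilde\mm_r$ be the level measures of $u$ and $\tilde u$. Note that $\delta<\hat R$, since $\mm(B)>0$. Put $\kappa:=\Psi'(\mm(A))>0$.

\noindent{\bf Step 2: first variation.} Let $Z\subset\{u=\delta\}$ be compact and non-empty, and put $Y_\eps:=Z^-\cap\{u\ge\delta-\eps\}$. The pair $(A\setminus Y_\eps^\delta,\ B\cup Y_\eps)$ is a competitor. By \eqref{eq:mono}, the measure added to $B$ is
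\[
\int_{\delta-\eps}^\delta\mm_r(Z^-)\,\d r\ge\eps\big(\mm_\delta(Z)+o(1)\big).
\]
Each point of $Y_\eps$ is within $\eps$ of $Z\subset B$. So the set removed from $A$ lies in
\[
\{\sfd(\cdot,Z)\le\delta+\eps\}\cap\{\delta\le\tilde u\le\delta+\eps\}.
\]
The measure $\tilde\mm_\delta$ is concentrated on $A$, and $A\cap\{\sfd(\cdot,Z)\le\delta\}\subset Z^-$. By \eqref{eq:usc}, the removed measure is therefore at most $\eps(\tilde\mm_\delta(Z^-)+o(1))$. Maximality gives
\begin{equation}\label{eq:var}
\mm_\delta(Z)\le\kappa\,\tilde\mm_\delta(Z^-).
\end{equation}
Enlarging $A$ instead of $B$ gives the same inequality with $u,\tilde u$ exchanged and $\kappa^{-1}$ in place of $\kappa$.

\noindent{\bf Step 3: comparison on both sides.} The function $w:=u-(\tilde u-\delta)^+$ is continuous, equals $u$ outside $A$, and equals $\delta-\tilde u$ on $A$. Since $X$ is geodesic, $w$ is 1-Lipschitz. Also $w^+=u$. The measure $\mm_0:=\tilde\mm_\delta$ extends upward for $\tilde u$, hence downward for $w$. With this choice, \eqref{eq:var} says that $\lambda(0,\delta)\le\kappa^{1/n}$.

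Let $j$ solve $j''+\frac{K'}nj=0$ with $j(0)>0$ and $j(\delta)=\kappa^{1/n}j(0)$. It is positive on $[0,\delta]$, because $\delta<R_{K',N}$. Put $x_-:=\min w$ and $x_+:=\max w$, so that $x_+-x_-\le D$. Apply Proposition \ref{prop:prop} with $r_0=0$ and $r_1=\delta$, and test it on the star $X$. We find that $j>0$ on $[0,x_+)$, and that
\[
\frac{\mm_r(X)}{j(r)^n}\ge\frac{\mm_\delta(X)}{j(\delta)^n}\ge\frac{\mm_s(X)}{j(s)^n}\qquad\text{for }0<r<\delta<s<x_+ .
\]
Normalize $j$ so that
\[
\int_0^\delta j^n=\int_0^\delta\mm_r(X)\,\d r=\mm(X\setminus(A\cup B)),
\]
which is positive as the measure of a non-empty open set. Then $\mm_\delta(X)\le j(\delta)^n$, and hence $\mm(B)\le\int_\delta^{x_+}j^n$. The same argument applies to $\tilde u$ and $j(\delta-\cdot)$, with the same normalization. It shows that $j>0$ on $(x_-,\delta]$ and that $\mm(A)\le\int_{x_-}^0j^n$.

\noindent{\bf Step 4: conclusion.} By \eqref{eq:trim}, for every $x\in(0,\delta)$,
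\[
j(x)^n\ge\I_{K',N,D}(v)\min\Big\{\frac{\mm(A)}v,\frac{\mm(B)}{1-v}\Big\}.
\]
Integrate over $(0,\delta)$ and use \eqref{eq:near} to get
\[
\mm(A_0^\delta)-v+2\xi\ge1-\mm(A)-\mm(B)\ge\delta\,\I_{K',N,D}(v)\min\Big\{\frac{v-\xi}v,\frac{\mm(B_0)-\xi}{1-v}\Big\}.
\]
Since $\mm(B_0)\le1-v$, letting $\xi\downarrow0$ gives \eqref{eq:goal}.
\end{proof}

\end{document}
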